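\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bK}{\mathbb K}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\oP}{\overline{\Psi}}
\newcommand{\rH}{\mathrm H}
\newcommand{\rN}{\mathrm N}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}

\title{On the third syzygies of determinantal rings, and their torsion}
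\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, over every field, the third Betti numbers of the ring defined by the $t\times t$ minors of a generic matrix. Hashimoto discovered that these numbers jump in characteristic $3$. We prove that in characteristic $p$ there is exactly one additional family of third syzygies for each power $q$ of $p$ with $3\leq q\leq t+1$, and that it is indexed by the square submatrices of size $t+q$. We also compute, in every characteristic and every homological degree, all graded Betti numbers of degree at most $2t+1$. As a consequence, we obtain the third $\Tor$ group over the integers, in which every prime occurs as torsion.
\end{abstract}
\maketitle

\section*{Introduction}

The ideal $I_t$ generated by the $t\times t$ minors of an $m\times n$ matrix of variables is among the most studied ideals of a polynomial ring $A$. Describing the minimal free resolution of $A/I_t$ is a classical problem -- see \cite{HashimotoSurvey} and \cite[Chapter~6]{Weyman} for an overview. In characteristic zero, the terms of the resolution were found by Lascoux \cite{Lascoux}, by means of Bott's theorem.

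Much less is known in positive characteristic, where Bott's theorem fails. The Betti numbers do not depend on the field for maximal minors \cite{EN}, for submaximal minors \cite{ABW81}, and for $t=\min(m,n)-2$ \cite{HK,Hashimoto91}. Kurano proved that the same is true of the second Betti number, for all $t$ \cite{Kurano}. The pattern breaks at the next step. In 1990, Hashimoto showed that the third Betti number is larger in characteristic $3$ than in characteristic $0$ whenever $2\leq t\leq \min(m,n)-3$ \cite{Hashimoto90}; a second proof is due to Roberts and Weyman \cite{RW}. In particular, $A/I_t$ has in general no minimal free resolution over $\bZ$. For $t=2$, this phenomenon reflects the $3$-torsion in the homology of chessboard complexes \cite{RR,SW}.

These results leave open the value of the third Betti number, which is the first one to depend on the field. To the best of our knowledge, it was not known for general $t$ in which degrees the third syzygies lie, nor whether any prime other than $3$ affects them.

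\subsection*{Statement of results}
Write $A=\mathrm{Sym}(E\otimes F)$, where $E$ and $F$ are vector spaces of dimensions $m$ and $n$ over a field $\bK$ of characteristic $p\geq 0$. Denote by $s_\lambda(E)$ the character of the Schur module $S_\lambda E$. For $0\leq j<d$, set
\[
L_{j,d}=\sum_{g+g'=j}s_{(g+1,1^{d-g-1})}(E)\,s_{(g'+1,1^{d-g'-1})}(F)\ .
\]
In characteristic zero, this is the character of the $j$-th linear syzygies of the ideal $I_{d-j}$. Its dimension is
\[
\ell_{j,d}=\sum_{g+g'=j}\binom{m+g}{d}\binom{d-1}{g}\binom{n+g'}{d}\binom{d-1}{g'}\ .
\]
Our main result is a complete description of the third syzygies -- \emph{cf.}~Theorem~\ref{thm:third}.

\begin{introtheorem}\label{intro:third}
Let $t\geq 1$. The space $\Tor_3^A(A/I_t,\bK)$ has character $L_{2,t+2}$ in degree $t+2$. It is isomorphic to $\Lambda^{t+q}E\otimes\Lambda^{t+q}F$ in degree $t+q$, for each power $q$ of $p$ with $3\leq q\leq t+1$, and it vanishes in all other degrees. In particular,
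\[
\beta_3(A/I_t)=\ell_{2,t+2}+\sum_{\substack{q=p^c\\ 3\leq q\leq t+1}}\binom{m}{t+q}\binom{n}{t+q}\ .
\]
\end{introtheorem}

Hashimoto's syzygies are the case $q=3$. The theorem shows that, as $t$ grows, every characteristic becomes exceptional, including $2$, and that the third syzygies get arbitrarily far from being linear. The closest precedent we know for this appearance of prime powers concerns the relations among Pfaffians in characteristic $2$ \cite{KuranoPf,HashimotoPf}.

The existence of the additional syzygies comes from a formula which holds in all homological degrees. Define power series $Y_p(z,u)=\sum_{w\geq 0}Y_{p,w}(z)u^w$ by $Y_0=1$ and
\[
Y_2=\prod_{\substack{c\geq 1,\ f\geq 0\\ (c,f)\neq(1,0)}}\frac{1}{1-z^{2^f+1}u^{2^{c+f}}}\ ,\qquad
Y_p=\prod_{c\geq 1}\Biggl(\frac{1}{1-z^2u^{p^c}}\prod_{f\geq 0}\frac{1+z^{2p^f+1}u^{p^{c+f}}}{1-z^{2p^{f+1}+2}u^{p^{c+f+1}}}\Biggr)\quad (p\text{ odd}).
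\]
We prove the following -- \emph{cf.}~Theorem~\ref{thm:range}.

\begin{introtheorem}\label{intro:range}
For $1\leq t\leq d\leq 2t+1$, we have
\[
\sum_{i\geq 0}\ch\Tor_i^A(I_t,\bK)_d\; z^i=\sum_{j+w=d-t}L_{j,d}\; z^j\; Y_{p,w}(z)\ .
\]
\end{introtheorem}

In this range, then, the Betti table in characteristic $p$ is a sum of shifted copies of the characteristic zero linear strands of $I_t,I_{t+1},\dots$, with multiplicities independent of $t$, $m$ and $n$. The multiplicities have a topological meaning: for odd $p$, the series $Y_p(z,z^2)/(1-z^4)$ is the mod $p$ Poincar\'e series of the Eilenberg--MacLane space $K(\bZ,4)$, see \cite{Cartan}. The bound on $d$ is optimal, since the second strand of Lascoux's resolution begins in degree $2t+2$. We do not determine $\Tor_i^A(A/I_t,\bK)_d$ when both $i\geq 4$ and $d\geq 2t+2$.

Our methods also give the integral version of Theorem~\ref{intro:third} -- see Theorem~\ref{thm:torsion}.

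\begin{introtheorem}\label{intro:torsion}
Let $A_\bZ=\bZ[x_{ij}]$. The torsion subgroup of $\Tor_3^{A_\bZ}(A_\bZ/I_t,\bZ)$ is the direct sum, over all prime powers $q=p^c$ with $3\leq q\leq t+1$, of $\binom{m}{t+q}\binom{n}{t+q}$ copies of $\bZ/p$ in degree $t+q$.
\end{introtheorem}

The proofs treat all sizes of minors at once. We construct a single bisimplicial algebra whose graded pieces resolve the modules $I_v/I_{v+1}$ in degrees at most $2v+1$. It is obtained by pairing two bar complexes, of the kind used by Akin, Buchsbaum and Rota to resolve Schur and Weyl modules \cite{AB,BR}; the pairing is a form of the biproduct of Grosshans, Rota and Stein \cite{GRS}. After setting the variables to zero, the homology of this algebra can be read off from Cartan's computation of bar constructions. In degrees above $2v+1$ the algebra is no longer a resolution, and we use its homology to show that the remaining candidates for third syzygies vanish.

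\subsection*{Conventions}
We write $\Lambda$ and $D$ for exterior and divided power algebras, and use the sign rule in tensor products of algebras. Given elements $\theta_1,\dots,\theta_l$ of an algebra, $\theta_S$ is the ordered product of the $\theta_i$ with $i\in S$. Quadratic elements of an exterior algebra have natural divided powers: if the $\theta_i$ are decomposable, then $(\sum_i\theta_i)^{(w)}=\sum_{|S|=w}\theta_S$. The conjugate of a partition $\lambda$ is $\lambda'$, and $[u^k]$ extracts the coefficient of $u^k$. We abbreviate $\Tor^A_i(M,\bK)$ to $\Tor_i(M)$. Since this commutes with field extensions, we assume that $\bK$ is algebraically closed.

\section{Basic notions}

In this section, we fix the notation and collect three lemmas, on determinantal ideals, on polynomial functors, and on bar constructions.

\subsection{Determinantal ideals}
Fix bases $\xi_1,\dots,\xi_m$ of $E$ and $\eta_1,\dots,\eta_n$ of $F$, and let $x_{ij}=\xi_i\otimes\eta_j$. The ring $A=\bK[x_{ij}]$ is graded by $\bZ^m\times\bZ^n$, with $x_{ij}$ in multidegree $(\epsilon_i,\epsilon_j)$, and characters are taken with respect to this grading. For $v\geq1$, set
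\[
M_v=I_v/I_{v+1}\ .
\]
By the straightening law \cite{DEP}, the integral forms of $I_v$ and $M_v$ are free Abelian groups compatible with base change, and
\begin{equation}\label{eq:straight}
\dim (M_v)_{v+k}=\sum_{|\mu|=k,\ \mu_1\leq v}\dim S_{(v,\mu)'}E\cdot\dim S_{(v,\mu)'}F\ .
\end{equation}
No information on syzygies is lost in passing from the ideals to the modules $M_v$.

\begin{lemma}\label{lem:ses}
For $t\geq 1$, over $\bK$ or over $\bZ$, there are short exact sequences
\[
0\to\Tor_i(I_t)\to\Tor_i(M_t)\to\Tor_{i-1}(I_{t+1})\to 0\ .
\]
\end{lemma}

\begin{proof}
We have to show that $\Tor_*(I_{t+1})\to\Tor_*(I_t)$ is zero. Let $J_l$ be the ideal generated by the $t$-minors which avoid the $l$-th row. By Laplace expansion, $I_{t+1}\subseteq J_l\subseteq I_t$. The ideal $J_l$ is extended from the polynomial ring on the other rows, so all the multidegrees of $\Tor_*(J_l)$ have $l$-th coordinate $0$. On the other hand, every multidegree of $\Tor_*(I_{t+1})$ has a non-zero $l$-th coordinate for some $l\leq m$.
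\end{proof}

\subsection{Polynomial functors}
We refer to \cite{Jantzen} for representations of algebraic groups. Denote by $\Delta(\mu)$ and $\nabla(\mu)$ the Weyl module and the dual Weyl module of highest weight $\mu$. Recall that $\Ext^i(\Delta(\lambda),\nabla(\mu))$ is $\bK$ if $i=0$ and $\lambda=\mu$, and is zero otherwise \cite[II.4.13]{Jantzen}. Modules with a Weyl filtration are closed under tensor products \cite[II.4.21]{Jantzen}. In particular, tensor products of divided and exterior powers have Weyl filtrations.

For $N\geq k$, evaluation at $\bK^N$ is an equivalence between homogeneous polynomial functors of degree $k$ and modules over the Schur algebra $S(N,k)$ \cite[Theorem~3.2]{FS}. For such a functor, or module, $X$ we write
\[
X_\mu=\Hom(X,\nabla(\mu))^*\ .
\]

\begin{defn}
Let $X$ and $X'$ be direct sums of homogeneous polynomial functors. Their \emph{pairing} $X\boxtimes X'$ is the vector space generated by bilinear symbols $\langle g,h\rangle$, for $g\in X(\bK^N)$, $h\in X'(\bK^N)$ and $N\geq 0$, subject to
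\[
\langle X(\phi)g,h\rangle=\langle g,X'(\phi^{T})h\rangle
\]
for all rectangular matrices $\phi$.
\end{defn}

Taking for $\phi$ a scalar matrix, we see that functors of different degrees pair to zero. In degree $k$, the equivalence above identifies $X\boxtimes X'$ with $X(\bK^N)\otimes_{S(N,k)}X'(\bK^N)$, where the first factor is a right module by transposition. The dual of this space is $\Hom(X,X'^{\circ})$, where $\circ$ is contravariant duality. In particular, $X\boxtimes\Delta(\mu)=X_\mu$.

\begin{lemma}\label{lem:pairing}
If $X$ and $X'$ have degree $k$ and have Weyl filtrations, then $X\boxtimes X'$ has a filtration with quotients $X_\mu\otimes X'_\mu$, for $|\mu|=k$, naturally in $X$ and $X'$.
\end{lemma}

\begin{proof}
List the partitions of $k$ in decreasing lexicographic order. The submodules of $X'$ generated by the weight spaces of the first $j$ partitions, for $j=1,2,\dots$, form a natural filtration with quotients $\Delta(\mu)\otimes X'_\mu$. The functor $X\boxtimes-$ is exact on modules with a Weyl filtration, by the vanishing of $\Ext^1(\Delta(\lambda),\nabla(\mu))$. Applying it to this filtration gives the statement.
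\end{proof}

\subsection{Bar constructions}\label{sec:bar}
Let $\Theta$ be an augmented algebra and $\varphi\colon\Theta\to R$ a map of supercommutative algebras. The \emph{bar construction} $B(\Theta,R)$ is the simplicial algebra with $B_r(\Theta,R)=\Theta^{\otimes r}\otimes R$. Its first face is given by the augmentation, its inner faces by multiplication, and its last face by $\varphi$. Its homology is $\Tor^\Theta(\bK,R)$. We write $\rN$ for normalised chains; the shuffle product makes the normalised chains of a simplicial algebra into a differential graded algebra.

All our complexes carry a second, non-negative, grading called \emph{weight}. The \emph{defect} of a homogeneous element is its homological degree minus its weight. In generating series, $z$ records the homological degree and $u$ the weight.

Let $\Gamma=D(e)$, with $e^{(w)}$ of degree $0$ and weight $w$, and set $\cB=B(\Gamma,\bK)$. Thus, $\cB_s=D(e_1,\dots,e_s)$. If $p>0$, then $\Gamma$ is the tensor product of the truncated polynomial algebras of height $p$ on the elements $e^{(p^c)}$. This leads to the following classical result.

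\begin{theorem}[Cartan \cite{Cartan}; see also \cite{Touze}]\label{thm:cartan}
There is a weight-preserving quasi-isomorphism of differential graded algebras $H\to\rN\cB$, where $H$ has zero differential and
\[
H=\Lambda(\tau_0)\ \ (p=0),\qquad H=\bigotimes_{c\geq0}D(\tau_c)\ \ (p=2),\qquad H=\bigotimes_{c\geq0}\Lambda(\tau_c)\otimes D(\omega_{c+1})\ \ (p\text{ odd}).
\]
Here $\tau_c$ has degree $1$, $\omega_c$ has degree $2$, and both have weight $p^c$. The image of $\tau_0$ is $e_1\in\cB_1$. If $p=2$, the image of $\tau_0^{(j)}$ is $e_1\cdots e_j\in\cB_j$.
\end{theorem}

Write $H=H^\circ\otimes H'$, where $H^\circ$ is the factor containing $\tau_0$. Then $H^\circ$ lies in defect $0$, while the augmentation ideal of $H'$ lies in negative defect. The weight series of $H^\circ$ is $P(u)=1+u$ if $p\neq2$, and $P(u)=(1-u)^{-1}$ if $p=2$.

Let $T(z,u)$ be the series of $\Tor^{H'}(\bK,\bK)$, graded by total degree and weight. The algebra $H'$ is a tensor product of exterior algebras and, for odd $p$, of truncated polynomial algebras of height $p$. These are generated by the $\tau_c^{(2^f)}$ if $p=2$, and by the $\tau_c$ and $\omega_c^{(p^f)}$ if $p$ is odd, where $c\geq1$ and $f\geq 0$. A generator of degree $h$ and weight $w$ contributes to $T$ the factor $(1-z^{h+1}u^w)^{-1}$ in the exterior case, and $(1+z^{h+1}u^w)/(1-z^{ph+2}u^{pw})$ in the truncated case. Therefore, in every characteristic,
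\begin{equation}\label{eq:Y}
Y_p(z,u)=\frac{1+zu}{P(zu)}\;T(z,u)\ .
\end{equation}

The next lemma will allow us to disregard the action of $H'$ on the modules that we meet.

\begin{lemma}\label{lem:rigid}
Let $\Theta$ be either $H^\circ$ or $\bK$, and let $\mathcal R\to\bK$ be the normalised bar resolution of $\bK$ over $H'$. Let $X$ be a differential graded module over $\Theta\otimes H'$ whose homology lies in defect $0$, and let $Q\subseteq\rH_*(X)$ be a graded subspace. Then there is a $\Theta\otimes H'$-linear chain map $\Theta\otimes\mathcal R\otimes Q\to X$ which induces the multiplication $\Theta\otimes Q\to\rH_*(X)$ in homology.
\end{lemma}

\begin{proof}
The source is free on elements $[h_1|\cdots|h_j]\otimes \kappa$, where the $h_i$ and $\kappa$ run over homogeneous bases of the augmentation ideal of $H'$ and of $Q$. Each $h_i$ has defect at most $-1$ and the bar degree adds $j$, so these elements have defect at most $0$. We define the map by induction on $j$. For $j=0$, choose a cycle representing $\kappa$. For $j>0$, the boundary of a basis element involves only shorter basis elements. Hence its image is already defined, and it is a cycle of negative defect. This cycle is a boundary in $X$, and we choose a homogeneous element bounding it.
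\end{proof}

\section{A model for determinantal ideals}

In this section, we construct complexes $\Psi(v)$ of free $A$-modules, show that they resolve $M_v$ in degrees at most $2v+1$, and compute their homology modulo the variables.

\subsection{The bisimplicial algebra}
We border the generic matrix with $r$ new rows and $s$ new columns:
\[
\begin{pmatrix}x_{ij}&a_{i\sigma}\\ b_{\rho j}&e_{\rho\sigma}\end{pmatrix},\qquad 1\leq\rho\leq r,\quad 1\leq\sigma\leq s\ .
\]
We also take exterior variables $\alpha_1,\dots,\alpha_m$ and $\beta_1,\dots,\beta_n$.

\begin{defn}\label{def:Psi}
The bisimplicial $A$-algebra $\Psi$ is given by
\[
\Psi_{r,s}=A\otimes\Lambda(\alpha_i,\beta_j,a_{i\sigma},b_{\rho j})\otimes D(e_{\rho\sigma})\ .
\]
In the $r$-direction, the first face sets the first new row to zero, the inner faces identify two consecutive new rows, and the degeneracies skip an index. The same is done with the columns in the $s$-direction. The last faces in the two directions are, respectively,
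\[
b_{rj}\mapsto\sum_i\alpha_ix_{ij},\quad e_{r\sigma}\mapsto\sum_i\alpha_ia_{i\sigma}
\qquad\text{and}\qquad
a_{is}\mapsto\sum_jx_{ij}\beta_j,\quad e_{\rho s}\mapsto\sum_jb_{\rho j}\beta_j\ .
\]
A divided power of $e_{\rho\sigma}$ is sent to the corresponding divided power of its image.
\end{defn}

The definition makes sense over $\bZ$. There the rings are torsion-free, so the simplicial identities can be checked on the variables. The only one which is not immediate holds because the two last faces, applied in either order, send $e_{rs}$ to $\sum\alpha_ix_{ij}\beta_j$.

We give weight $1$ to the variables $x,a,b,e$, and weight $0$ to $\alpha,\beta$. The multidegrees of $a_{i\sigma}$, $b_{\rho j}$, $\alpha_i$, $\beta_j$ and $e_{\rho\sigma}$ are $(\epsilon_i,0)$, $(0,\epsilon_j)$, $(-\epsilon_i,0)$, $(0,-\epsilon_j)$ and $0$. When taking characters, we add $1$ to every coordinate, so that $\Lambda^{m-j}(\alpha)$ has the character of $\Lambda^jE$. Accordingly, the \emph{row degree} and the \emph{column degree} of a monomial are
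\[
m-\deg_\alpha+\deg_a+\deg_x\qquad\text{and}\qquad n-\deg_\beta+\deg_b+\deg_x\ .
\]
Faces and degeneracies preserve weight and multidegree. Let $\Psi^{d,k}$ be the part of $\Psi$ of weight $k$ whose row and column degrees are both $d$. We use the same symbol for a bisimplicial module and for its unnormalised total complex. Then
\[
\Psi(v)=\bigoplus_{k\geq0}\Psi^{v+k,k}
\]
is a complex of graded free $A$-modules, with $\Psi^{d,k}$ in degree $d$.

To study these complexes, we separate the rows from the columns. For a vector space $V$, consider the simplicial algebras
\[
\cE(V)=B\bigl(D(V),\Lambda(\alpha)\otimes\Lambda(E\otimes V)\bigr)\ ,\qquad
\cF(V)=B\bigl(D(V),\Lambda(F\otimes V)\otimes\Lambda(\beta)\bigr)\ .
\]
They are defined by the maps of divided power algebras which send $y\in V$ to $\sum_i\alpha_i(\xi_i\otimes y)$ and to $\sum_j(\eta_j\otimes y)\beta_j$. Each $\cE_r$ and each $\cF_s$ is a direct sum of polynomial functors of $V$ with Weyl filtrations. We write
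\[
\cE_r(\bK)=D(y_1,\dots,y_r)\otimes\Lambda(\alpha,\xi)\ ,\qquad \cF_s(\bK)=D(y'_1,\dots,y'_s)\otimes\Lambda(\eta,\beta)\ .
\]
The pairing $\cE_r\boxtimes\cF_s$ is a supercommutative algebra, with product
\[
\langle g_1,h_1\rangle\langle g_2,h_2\rangle=(-1)^{|h_1||g_2|}\langle\iota_1(g_1)\iota_2(g_2),\iota_1(h_1)\iota_2(h_2)\rangle\ .
\]
Here $|\cdot|$ is the parity, and $\iota_1,\iota_2$ are induced by the inclusions of the summands of $\bK^{N_1}\oplus\bK^{N_2}$.

\begin{lemma}\label{lem:iso}
There is an isomorphism of bisimplicial algebras $\Psi\to\cE\boxtimes\cF$, given by $\alpha_i\mapsto\langle\alpha_i,1\rangle$, $\beta_j\mapsto\langle1,\beta_j\rangle$ and
\[
x_{ij}\mapsto\langle\xi_i,\eta_j\rangle,\qquad a_{i\sigma}\mapsto\langle\xi_i,y'_\sigma\rangle,\qquad b_{\rho j}\mapsto\langle y_\rho,\eta_j\rangle,\qquad e_{\rho\sigma}^{(w)}\mapsto\langle y_\rho^{(w)},y_\sigma'^{(w)}\rangle\ .
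\]
\end{lemma}

\begin{proof}
The transpose of the sum map $\bK^2\to\bK$ is the diagonal. Hence, for $g_1,g_2\in\cE_r(\bK)$ and $h\in\cF_s(\bK)$, we have the Laplace identity
\begin{equation}\label{eq:laplace}
\langle g_1g_2,h\rangle=\sum(-1)^{|h_1||g_2|}\langle g_1,h_1\rangle\langle g_2,h_2\rangle\ ,
\end{equation}
where $\sum\iota_1(h_1)\iota_2(h_2)$ is the image of $h$ under the diagonal. There is a similar identity in the second variable. Applied to $\langle\xi_i\xi_i,y_\sigma'^{(2)}\rangle$, to $\langle y_\rho^{(2)},\eta_j\eta_j\rangle$ and to $\langle y_\rho^{(w)}y_\rho^{(w')},y_\sigma'^{(w+w')}\rangle$, these identities give the exterior and divided power relations. So the assignment defines a map of algebras.

The target is spanned by products of symbols $\langle g,h\rangle$, where $g\in\cE_r(\bK)$ and $h\in\cF_s(\bK)$ are monomials. The variables $\alpha_i$ and $\beta_j$ factor out of such a symbol. If $g$ or $h$ is a product of two monomials of positive degree in $V$, the Laplace identities express $\langle g,h\rangle$ through symbols of lower degree. By induction, the map is surjective.

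By Lemma~\ref{lem:pairing}, the dimension of the degree $k$ part of the target is the Hall inner product of the characters of $\cE_r$ and $\cF_s$ in degree $k$. By the Cauchy identities, this is
\[
[u^k]\ 2^{m+n}(1+u)^{ms+rn}(1-u)^{-mn-rs}\ ,
\]
which is also the dimension of the weight $k$ part of $\Psi_{r,s}$. Thus the map is bijective.

Faces and degeneracies are maps of algebras on both sides, so it is enough to compare them on generators. The only case which is not immediate is that of a last face applied to a divided power. It follows from \eqref{eq:laplace}, which gives $\langle\prod_{i\in S}\alpha_i\xi_i,y_\sigma'^{(|S|)}\rangle=\prod_{i\in S}\alpha_ia_{i\sigma}$, and from its analogue for $\cF$.
\end{proof}

Let $\cE^{v,k}$ be the part of $\cE$ of degree $k$ in $V$, in which the degree in $\alpha$ and the total degree in the factors $D(V)$ add up to $m-v$. Define $\cF^{v,k}$ likewise. Under the isomorphism of Lemma~\ref{lem:iso}, we have
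\begin{equation}\label{eq:split}
\Psi^{v+k,k}=\cE^{v,k}\boxtimes\cF^{v,k}\ .
\end{equation}

\subsection{The model is acyclic in low degrees}
We start with the two factors in \eqref{eq:split}.

\begin{proposition}\label{prop:oneside}
Let $v\geq0$, and let $\mu$ be a partition of $k$ with at most $\dim V$ parts. The homology of the complex $\cE^{v,k}(V)_\mu$ satisfies the following:
\begin{enumerate}
\item $\rH_0$ has dimension $\dim S_{(v,\mu)'}E$ if $\mu_1\leq v$, and is zero otherwise;
\item if $\mu_1\leq v+1$, then $\rH_i=0$ for all $i>0$.
\end{enumerate}
The same holds for $\cF$, with $F$ in place of $E$.
\end{proposition}

\begin{proof}
Let $G=\GL(\bK\oplus V)$, and let $\mathsf P=\mathsf L\ltimes\mathsf U$ be the stabiliser of $V$. Here $\mathsf L=\GL_1\times\GL(V)$ and $\mathsf U\cong V$. The $G$-module $W=\Lambda(E\otimes(\bK\oplus V))$ has a Weyl filtration. By the dual Cauchy identity, $\Delta(\lambda)$ occurs in it $\dim S_{\lambda'}E$ times.

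Let $\alpha_i$ act on $W$ as the derivative with respect to $\xi_i\otimes1$. Then $W$ is a free module of rank one over $\Lambda(\alpha)\otimes\Lambda(E\otimes V)$, generated by $\prod_i(\xi_i\otimes1)$. For a suitable choice of sign in $\mathsf U\cong V$, an element $y\in\mathsf U$ acts as multiplication by $\prod_i(1+\alpha_i(\xi_i\otimes y))$. Thus the distribution algebra $D(V)$ of $\mathsf U$ acts through the map which defines $\cE(V)$.

Let $Z$ be the $\mathsf P$-module $\nabla(\mu)$, on which $\GL_1$ acts with weight $v$ and $\mathsf U$ acts trivially. The Hochschild complex of $\mathsf U$ with coefficients in $\Hom_\bK(W,Z)$ is the graded $\Hom_\bK(\cE(V),Z)$. Its terms have good filtrations, so they have no higher $\mathsf L$-cohomology. Therefore its $\mathsf L$-invariants compute $\Ext^*_{\mathsf P}(W,Z)$. These invariants form the dual of $\cE^{v,k}(V)_\mu$.

Now use the spectral sequence
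\[
\Ext^i_G(W,R^j\ind_{\mathsf P}^GZ)\Longrightarrow\Ext^{i+j}_{\mathsf P}(W,Z)
\]
of \cite[I.4.5]{Jantzen}. By Kempf's vanishing theorem \cite[II.4.5]{Jantzen} for $\mathsf L$, the module $R^j\ind_{\mathsf P}^GZ$ is the $j$-th cohomology of the line bundle of weight $(v,\mu)$ on the flag variety of $G$. If $\mu_1\leq v$, this is $\nabla(v,\mu)$ for $j=0$ and zero for $j>0$, again by Kempf's theorem. Both claims then follow from the Weyl filtration of $W$. If $\mu_1>v$, the weight is not dominant and the module vanishes for $j=0$. If $\mu_1=v+1$, it vanishes for all $j$ by \cite[II.5.4]{Jantzen}.
\end{proof}

We shall also need a special case, which is a form of Wilson's theorem on inclusion matrices \cite{Wilson}. We say that a module $X$ over a weight-graded algebra $\Theta$ is \emph{free up to weight $w$} if there is a graded subspace $Q\subseteq X$ such that $\Theta\otimes Q\to X$ is bijective in all weights at most $w$.

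\begin{corollary}\label{cor:boolean}
Let $U_l=\bK[\theta_1,\dots,\theta_l]/(\theta_1^2,\dots,\theta_l^2)$, with each $\theta_i$ of weight $1$, and let $e^{(j)}\in\Gamma$ act on it as $\sum_{|S|=j}\theta_S$. Then $U_l$ is free over $\Gamma$ up to weight $(l+1)/2$.
\end{corollary}

\begin{proof}
Let $2k\leq l+1$. Take $m=l$, $V=\bK$, $\mu=(k)$ and $v=l-k$, and put $\theta_i=\alpha_i\xi_i$. The monomials in which $\alpha_i$ and $\xi_i$ have the same exponent, for all $i$, span a direct summand of $\cE^{v,k}(\bK)$. This summand is the weight $k$ part of $B(\Gamma,U_l)$. Since $k\leq v+1$, Proposition~\ref{prop:oneside} shows that $\Tor_1^\Gamma(\bK,U_l)$ vanishes in weight $k$. Hence a minimal presentation of $U_l$ has no relations of weight at most $(l+1)/2$.
\end{proof}

\begin{theorem}\label{thm:acyclic}
For $v\geq1$, over $\bK$ or over $\bZ$, we have $\rH_0(\Psi(v))\cong M_v$ and $\rH_1(\Psi(v))=0$. Moreover, $\rH_i(\Psi(v))_d=0$ for all $i>0$ and $d\leq2v+1$.
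\end{theorem}

\begin{proof}
We first work over $\bK$. By \eqref{eq:split} and Lemma~\ref{lem:pairing}, the complex $\Psi^{v+k,k}$ has a filtration with quotients $\cE^{v,k}_\mu\otimes\cF^{v,k}_\mu$, for $|\mu|=k$. By Proposition~\ref{prop:oneside}, the homology of such a quotient lies in degree $0$ if $\mu_1\leq v+1$, and in degrees at least $2$ if $\mu_1>v$. This proves both vanishing statements. Comparing with \eqref{eq:straight}, we also get $\dim\rH_0(\Psi^{v+k,k})\leq\dim(M_v)_{v+k}$.

The $A$-module $\Psi(v)_{0,0}$ is free on the monomials $\alpha_S\beta_{S'}$ with $|S|=m-v$ and $|S'|=n-v$. Send such a monomial to the cofactor obtained by deleting the rows in $S$ and the columns in $S'$, with its usual sign. The boundaries are spanned by multiples of the elements $\sum_i\alpha_ix_{ij}$ and $\sum_jx_{ij}\beta_j$. Their images are multiples of Laplace expansions of determinants of size $v+1$, so they lie in $I_{v+1}$. We obtain a surjection $\rH_0(\Psi(v))\to M_v$ which respects characters, and it is bijective by the inequality above.

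Over $\bZ$, the same surjection is defined, and all the groups involved are finitely generated in each degree. Since $M_v$ is a free Abelian group, the statements follow from those over fields by universal coefficients.
\end{proof}

\subsection{Homology modulo the variables}
Let $\oP=\Psi\otimes_A\bK$ be obtained by setting all the $x_{ij}$ to zero. Our goal is to write $\oP$ as a derived tensor product over the algebra $H$ of Theorem~\ref{thm:cartan}.

Consider the simplicial algebra $C=\Lambda(\alpha)\otimes B(\Lambda(a_1,\dots,a_m),\bK)$, so that $C_s=\Lambda(\alpha_i,a_{i\sigma})$. It is a $\cB$-algebra via $e_\sigma\mapsto\sum_i\alpha_ia_{i\sigma}$. Its homology is
\[
\rH_*(C)=\Lambda(\alpha)\otimes D(\zeta_1,\dots,\zeta_m)\ ,
\]
where $\zeta_i$ is the class of $a_{i1}\in C_1$. In particular, it lies in defect $0$. The part $C^d$ of row degree $d$ is a $\cB$-submodule. In weight $g$, its homology has the character of $D^gE\otimes\Lambda^{d-g}E$. For $d\geq1$, Pieri's rule then shows that the weight series of $\rH_*(C^d)$ is
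\begin{equation}\label{eq:hooks}
(1+u)\,h_E(u)\ ,\qquad\text{where}\quad h_E(u)=\sum_{g=0}^{d-1}s_{(g+1,1^{d-g-1})}(E)\,u^g\ .
\end{equation}

\begin{lemma}\label{lem:free}
Each multigraded component of $\rH_*(C^d)$ is free over $H^\circ$ up to weight $(d+1)/2$.
\end{lemma}

\begin{proof}
Put $\theta_i=\alpha_i\zeta_i$. By Theorem~\ref{thm:cartan}, $\tau_0$ acts as $\sum_i\theta_i$. If $p=2$, then $\tau_0^{(j)}$ acts as the class of $\prod_{\sigma\leq j}\sum_i\alpha_ia_{i\sigma}$, which is $\sum_{|S|=j}\theta_S$.

The multigraded components are the tensor products $X=X_1\otimes\dots\otimes X_m$, indexed by non-negative integers with $d_1+\dots+d_m=d$. If $d_i=0$, then $X_i$ is spanned by $\alpha_i$, and $\theta_i$ acts as zero. If $d_i>0$, then $X_i$ has basis $\zeta_i^{(d_i-1)}$, $\alpha_i\zeta_i^{(d_i)}$, and $\theta_i$ sends the first element to $d_i$ times the second.

Suppose that $p\neq2$. If some $d_i$ is non-zero in $\bK$, then $(X,\tau_0)$ is a tensor product of complexes, one of which is exact. So it is exact, and $X$ is free over $\Lambda(\tau_0)$. Otherwise every non-zero $d_i$ is at least $2$, and $X$ lies in weights at least $\sum_{d_i>0}(d_i-1)\geq d/2$. Only one integer lies between $d/2$ and $(d+1)/2$, and we take for $Q$ the part of $X$ of that weight.

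Suppose that $p=2$, so that $H^\circ\cong\Gamma$ as weight-graded algebras. Let $l$ be the number of odd $d_i$. Then $X$ is a direct sum of copies of $U_l$, with weights shifted by at least $\sum_{d_i>0}(d_i-1)\geq(d-l)/2$. We conclude by Corollary~\ref{cor:boolean}.
\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{thm:M}
For $1\leq v\leq d\leq2v+1$, we have
\[
\sum_{i\geq0}\ch\Tor_i(M_v)_d\;z^i=[u^{d-v}]\ (1+zu)\,h_E(zu)\,h_F(zu)\,Y_p(z,u)\ .
\]
\end{theorem}

\begin{proof}
Put $k=d-v$, so that $k\leq(d+1)/2$. By Theorem~\ref{thm:acyclic}, we have $\Tor_i(M_v)_d=\rH_i(\oP^{d,k})$.

Define a bisimplicial algebra by
\[
C'_{r,s}=\Lambda(\beta_j,b_{\rho j})\otimes D(e_{\rho\sigma})\otimes\cB_s\ .
\]
Its last face in the $r$-direction is $b_{rj}\mapsto0$, $e_{r\sigma}\mapsto e_\sigma$. All the other structure maps are those of $\Psi$ and, in the $s$-direction, of $\cB$. Then $C'_{r,s}$ is free over $\cB_s$, and Definition~\ref{def:Psi} gives an equality of bisimplicial algebras
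\[
\oP_{r,s}=C'_{r,s}\otimes_{\cB_s}C_s\ .
\]
For fixed $s$, we have
\[
C'_{\bullet,s}=\Lambda(\beta)\otimes B(\Lambda(b_1,\dots,b_n),\bK)\otimes B(\cB_s,\cB_s)\ ,
\]
and the last factor has homology $\bK$. So the degeneracy $C'_{\bullet,0}\to C'_{\bullet,s}$ is a quasi-isomorphism for all $s$, and $C'$ has the same homology as $C'_{\bullet,0}$. The latter is the analogue of $C$ for the space $F$. Let $X'$ be the normalised complex of the diagonal of $C'$, in column degree $d$. We have shown that $\rH_*(X')$ lies in defect $0$, and has weight series $(1+u)h_F(u)$.

By freeness, $C'\otimes_\cB C$ is resolved by the two-sided bar construction with terms $C'\otimes\cB^{\otimes j}\otimes C$. We pass to the diagonal and apply the Eilenberg--Zilber shuffle maps to these terms. This shows that the part of $\oP$ of row and column degree $d$ is quasi-isomorphic to
\[
X'\otimes^{\mathbf L}_{\rN\cB}\rN C^d\ \simeq\ X'\otimes^{\mathbf L}_H\rN C^d\ .
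\]

By Lemmas~\ref{lem:free} and~\ref{lem:rigid}, there are a multigraded subspace $Q\subseteq\rH_*(C^d)$ and an $H$-linear map $H^\circ\otimes\mathcal R\otimes Q\to\rN C^d$ which is a quasi-isomorphism in weights at most $k$. All weights are non-negative. Hence, in weights at most $k$,
\[
X'\otimes^{\mathbf L}_H\rN C^d\ \simeq\ (X'\otimes^{\mathbf L}_{H'}\bK)\otimes Q\ .
\]
Next, apply Lemma~\ref{lem:rigid} to $X'$, with $\Theta=\bK$ and with the whole of $\rH_*(X')$ as subspace. It shows that $X'$ is quasi-isomorphic to the trivial $H'$-module $\rH_*(X')$. All these maps can be chosen to preserve the multigrading. Therefore $\rH_*(\oP^{d,k})$ is the weight $k$ part of
\[
\rH_*(X')\otimes\Tor^{H'}(\bK,\bK)\otimes Q\ .
\]
By \eqref{eq:hooks}, the weight series of $Q$ agrees with $(1+u)h_E(u)/P(u)$ up to weight $k$. Both $Q$ and $\rH_*(X')$ lie in defect $0$, so the statement follows from \eqref{eq:Y}.
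\end{proof}

It remains to control the degrees above $2v+1$, in homological degree at most $2$. Let $\mathcal D$ be the quotient of $\oP$ by the ideal generated by all the $a_{i\sigma}$ and $b_{\rho j}$. Thus $\mathcal D_{r,s}=\Lambda(\alpha,\beta)\otimes D(e_{\rho\sigma})$, and the last faces of $\mathcal D$ set the last row, or column, to zero.

\begin{lemma}\label{lem:low}
The following hold over $\bK$ and over $\bZ$.
\begin{enumerate}
\item If $k\geq2$, then $\rH_1(\oP^{d,k})=0$.
\item If $k\geq3$, then $\rH_2(\oP^{d,k})\to\rH_2(\mathcal D^{d,k})$ is injective. Its target is spanned by the classes of $\alpha_S\beta_{S'}e_{11}^{(k)}\in\mathcal D_{1,1}$, with $|S|=m-d$ and $|S'|=n-d$, and is annihilated by $\binom kj$ for all $0<j<k$.
\end{enumerate}
\end{lemma}

\begin{proof}
No face raises the total degree $w$ in the variables $e_{\rho\sigma}$. So this degree defines an increasing filtration of $\oP^{d,k}$, whose top quotient, for $w=k$, is $\mathcal D^{d,k}$. The associated graded of $\oP$ is the bisimplicial module
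\[
(r,s)\mapsto B_r(\Lambda(b),\bK)\otimes B_s(\Lambda(a),\bK)\otimes\mathcal D_{r,s}\ ,
\]
and similarly over $\bZ$. The homology of the first two factors is free and lies in defect $0$. The weight $0$ part of $\mathcal D$ is constant. Its positive weight part vanishes if $r=0$ or $s=0$, so it starts in total degree $2$. By the K\"unneth formula, the homology of the $w$-th quotient of $\oP^{d,k}$ lies in degree $k$ if $w=0$, and in degrees at least $k-w+2$ if $w>0$. This proves (1) and the injectivity in (2).

In total degree $2$, the complex $\mathcal D^{d,k}$ has the stated monomials as a basis. Finally, for $0<j<k$, the boundary of $e_{11}^{(j)}e_{21}^{(k-j)}\in\mathcal D_{2,1}$ is $\pm\binom kje_{11}^{(k)}$.
\end{proof}

\begin{proposition}\label{prop:vanish}
If $v\geq1$ and $d\geq2v+2$, then $\Tor_2(M_v)_d=0$.
\end{proposition}

\begin{proof}
Put $k=d-v$, so that $k\geq v+2\geq3$. By Theorem~\ref{thm:acyclic}, a free resolution of $M_v$ is obtained from $\Psi(v)$ by adding generators in homological degrees at least $3$, those in degree $3$ killing $\rH_2(\Psi(v))$. Hence $\Tor_2(M_v)_d$ is the cokernel of $\rH_2(\Psi^{d,k})\to\rH_2(\oP^{d,k})$. By Lemma~\ref{lem:low}, it suffices to lift each monomial $\alpha_S\beta_{S'}e_{11}^{(k)}$ of $\mathcal D^{d,k}$ to a cycle of $\Psi^{d,k}$.

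Let $\Omega$ be the complement of $S$ in $\{1,\dots,m\}$, which has $d$ elements. Choose $\Omega_0\subseteq\Omega$ with $|\Omega_0|=v+1$. With $\theta_i=\alpha_i\xi_i$, set
\[
\gamma=\alpha_S\sum_{J\subseteq\Omega_0}(-1)^{|J|}\,\theta_J\;y_1^{(k-|J|)}\ \in\ \cE_1^{v,k}(\bK)\ .
\]
As $k>v+1$, every term has positive degree in $y_1$. So the first face of $\gamma$ is zero. Its last face is
\[
\alpha_S\sum_{J\subseteq\Omega_0}(-1)^{|J|}\,\theta_J\Bigl(\sum_i\theta_i\Bigr)^{(k-|J|)}
=\alpha_S\sum_{\substack{J'\subseteq\Omega\\ |J'|=k}}\theta_{J'}\sum_{J\subseteq\Omega_0\cap J'}(-1)^{|J|}\ .
\]
Since $|\Omega_0|+|J'|=d+1$, the set $\Omega_0\cap J'$ is never empty, and this face is zero too.

Define $\gamma'\in\cF_1^{v,k}(\bK)$ from $S'$ in the same way. By Lemma~\ref{lem:iso}, all four faces of $\langle\gamma,\gamma'\rangle\in\Psi^{d,k}_{1,1}$ vanish, so it is a cycle. The terms with $J\neq\emptyset$ have degree more than $m-d$ in $\alpha$, and therefore vanish in $\mathcal D^{d,k}$. The same applies to $\gamma'$. Thus the image of $\langle\gamma,\gamma'\rangle$ in $\mathcal D^{d,k}$ is $\pm\alpha_S\beta_{S'}e_{11}^{(k)}$, as required.
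\end{proof}

\section{Applications}

We now return to the ideals $I_t$. Our first application is the formula for their Betti numbers in low degrees.

\begin{theorem}\label{thm:range}
For $1\leq t\leq d\leq2t+1$, we have
\[
\sum_{i\geq 0}\ch\Tor_i(I_t)_d\; z^i=\sum_{j+w=d-t}L_{j,d}\; z^j\; Y_{p,w}(z)\ .
\]
\end{theorem}

\begin{proof}
Put $k=d-t$. Since $\Tor_*(I_{d+1})_d=0$, repeated use of Lemma~\ref{lem:ses} gives
\[
\ch\Tor_i(I_t)_d=\sum_{l=0}^k(-1)^l\ch\Tor_{i-l}(M_{t+l})_d\ .
\]
Theorem~\ref{thm:M} applies to each $M_{t+l}$. Hence the series in the statement is
\[
\sum_{l=0}^k(-z)^l\,[u^{k-l}]\,(1+zu)\,h_E(zu)\,h_F(zu)\,Y_p(z,u)=[u^k]\ h_E(zu)\,h_F(zu)\,Y_p(z,u)\ .
\]
To conclude, note that $L_{j,d}=[u^j]\,h_E(u)h_F(u)$.
\end{proof}

For a prime $p$, let $q_p$ be the least power of $p$ which is at least $3$. Thus $q_2=4$, and $q_p=p$ for odd $p$.

\begin{corollary}
Let $1\leq t\leq d\leq2t+1$. The Betti numbers $\beta_{i,d}(I_t)$ in characteristic $p$ agree with those in characteristic $0$, for all $i$, if and only if
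\[
\min(d,\,m,\,n,\,m+n-d)<t+q_p\ .
\]
\end{corollary}

\begin{proof}
The series $Y_p=1+(z^2+z^3)u^{q_p}+\cdots$ has non-negative coefficients. Moreover, $L_{j,d}\neq0$ exactly when $j\geq\max(d-m,0)+\max(d-n,0)$. So Theorem~\ref{thm:range} has a non-zero term with $w>0$ exactly when $j=d-t-q_p$ satisfies this inequality. This is the negation of the stated condition.
\end{proof}

Our second application is the main result of the paper.

\begin{theorem}\label{thm:third}
Let $t\geq1$. The space $\Tor_3(A/I_t)_d$ has character $L_{2,d}$ if $d=t+2$. It is isomorphic to $\Lambda^dE\otimes\Lambda^dF$, as a representation of $\GL(E)\times\GL(F)$, if $d-t$ is a power of $p$ with $3\leq d-t\leq t+1$. It is zero in all other cases.
\end{theorem}

\begin{proof}
We have $\Tor_3(A/I_t)=\Tor_2(I_t)$, and this embeds in $\Tor_2(M_t)$ by Lemma~\ref{lem:ses}. By Proposition~\ref{prop:vanish}, it vanishes in degrees $d\geq2t+2$. For $d\leq2t+1$, we take the coefficient of $z^2$ in Theorem~\ref{thm:range}, using
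\[
Y_p(z,u)\equiv1+z^2\sum_{q=p^c\geq3}u^q\pmod{z^3}\ .
\]
This coefficient is $L_{2,d}$ if $d-t=2$, it is $L_{0,d}$ if $d-t\geq 3$ is a power of $p$, and it is zero otherwise. Finally, $L_{0,d}$ is the character of $\Lambda^dE\otimes\Lambda^dF$. This representation is irreducible or zero, so it is determined by its character.
\end{proof}

\begin{example}
Take $t=2$, $m=n=5$ and $p=3$. Then $\beta_{3,5}(A/I_2)=1$, which is Hashimoto's example. In multidegree $(1^5,1^5)$, the space $\Tor_i(I_2)$ is the $i$-th reduced homology of the $5\times5$ chessboard complex \cite{RR}. Theorem~\ref{thm:range} gives dimension $1$ for $i=2$, and $\binom83+1=57$ for $i=3$. This agrees with the reduced Euler characteristic $-56$ of that complex, and with its second integral homology group $\bZ/3$, see \cite{SW}.

The smallest examples at the primes $2$ and $5$ are the following. For the $3$-minors of a $7\times7$ matrix, $\beta_{3,7}(A/I_3)$ is $1$ in characteristic $2$, and $0$ in all other characteristics. For the $4$-minors of a $9\times9$ matrix, $\beta_{3,9}(A/I_4)$ is $1$ in characteristic $5$, and $0$ in all other characteristics.
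\end{example}

The last application concerns torsion. The Betti numbers over fields count the cyclic summands of the integral groups, and Lemma~\ref{lem:low} determines their orders.

\begin{theorem}\label{thm:torsion}
Let $t\geq1$. The group $\Tor_3^{A_\bZ}(A_\bZ/I_t,\bZ)_{t+k}$ is free of rank $\ell_{2,t+2}$ if $k=2$. It is a direct sum of $\binom m{t+k}\binom n{t+k}$ copies of $\bZ/p$ if $k$ is a power of a prime $p$ and $3\leq k\leq t+1$. It is zero in all other cases.
\end{theorem}

\begin{proof}
Write $G_i=\Tor_i^{A_\bZ}(I_t,\bZ)_{t+k}$, so that the group in question is $G_2$. It is computed by the Koszul complex of $I_t$, which consists of finitely generated free Abelian groups in each degree. In particular, $G_2=0$ for $k<2$.

Let $k\geq2$. By Lemma~\ref{lem:ses} and Theorem~\ref{thm:acyclic}, for $i\leq2$ the group $G_i$ is a subquotient of the integral homology $\rH_i(\oP^{t+k,k})$. So $G_1=0$ by Lemma~\ref{lem:low}, and universal coefficients give $G_2\otimes\bK\cong\Tor_3(A/I_t)_{t+k}$ for every field $\bK$.

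If $k=2$, the dimension of this space is $\ell_{2,t+2}$ in all characteristics, by Theorem~\ref{thm:third}. Hence $G_2$ is free of that rank. If $k\geq3$, Lemma~\ref{lem:low} shows that $G_2$ is annihilated by the greatest common divisor of the $\binom kj$ with $0<j<k$. This number is $p$ if $k$ is a power of a prime $p$, and it is $1$ otherwise. In the first case $G_2=G_2\otimes\bF_p$, and its dimension is given by Theorem~\ref{thm:third}.
\end{proof}

\end{document}
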